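\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\rd}{rd}

\title{Full number fields of bounded Galois root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A number field of degree $m$ is called full if its Galois closure has group $A_m$ or $S_m$. We prove that there is a constant $C$ such that infinitely many Galois extensions of $\Q$ with alternating or symmetric group have root discriminant at most $C$. These extensions can be taken unramified outside a single finite set of primes, and their number for a given $m$ is unbounded. They are obtained from Hurwitz covers which describe the motion of one branch point on the curves of a Golod--Shafarevich tower. We show that all of these covers split over $p$-adic disks of one fixed radius, and we deduce that a single integer specialization preserves all of their Galois groups.
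\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $K$ be a number field of degree $m$, and let $L$ be its Galois closure over $\Q$. We say that $K$ is \emph{full} if $\Gal(L/\Q)$ is $A_m$ or $S_m$. Following \cite{JR}, we measure the ramification of $K$ by its \emph{Galois root discriminant}
$$\rd(L)=|\mathrm{disc}(L)|^{1/[L:\Q]}.$$
We have $\rd(K)\le \rd(L)$, and each ramified prime $p$ contributes a factor of at least $p^{1/2}$ to $\rd(L)$. A bound on $\rd(L)$ therefore bounds the root discriminant of $K$, confines the ramification to a finite set of primes, and limits the wild ramification at each of them.

The class field towers of Golod and Shafarevich \cite{GS} supply infinitely many Galois fields of bounded root discriminant. The fields in such a tower are solvable over a fixed field, so only finitely many of them contain a full field as their defining subfield. In this paper we show that there is also an infinite family whose Galois groups are alternating or symmetric.

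For a field $F$ we write $G_F$ for its absolute Galois group. The absolute value on $\C_p$ is normalized by $|p|_p=1/p$, and $p$-adic analytic spaces are those of \cite{Berkovich}. A finite cover \emph{splits} over a space if it is a disjoint union of copies of that space.

\subsection{Full fields with bounded ramification}\label{sec1.1}

Our main result is the following.

\begin{thm}\label{thm rd}
There is a constant $C$ such that the number of Galois extensions $L/\Q$ with group $A_m$ or $S_m$ and with $\rd(L)\le C$ is unbounded as $m\to\infty$. In particular, there are infinitely many full fields of Galois root discriminant at most $C$.
\end{thm}

It is a consequence of a more precise statement about the local behavior of the fields.

\begin{thm}\label{thm main}
There exist a finite set of primes $S$ and finite Galois extensions $E_p/\Q_p$, for $p\in\{2,3,7\}$, with the following property. For every $n$ there are an integer $m\ge n$ and $n$ pairwise non-isomorphic full fields of degree $m$ whose Galois closures $L$ satisfy these conditions:

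a) $L$ is unramified at all primes outside $S$;

b) $L$ is tamely ramified at all primes other than $2$, $3$ and $7$;

c) $L$ embeds in $E_p$ for $p\in\{2,3,7\}$.
\end{thm}

\begin{rmk}\label{rmk history}
Malle and Roberts \cite{MR} asked whether infinitely many full fields can be unramified outside a given finite set of primes. Bhargava's mass heuristic \cite{Bhargava}, applied uniformly in the degree, suggests that this never happens, and Roberts conjectured as much in \cite{RobertsWild}. Roberts and Venkatesh \cite{RV} later found Hurwitz covers of unbounded degree with full monodromy and a fixed set of bad primes. They conjectured that it does happen whenever the set contains all primes dividing the order of a nonabelian finite simple group. The missing step is specialization, because Hilbert's irreducibility theorem says nothing about the few points at which the ramification stays inside the given set. Numerical evidence is given in \cite{RobertsHNF}.

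Part (a) of Theorem \ref{thm main} establishes that conjecture for every set containing $S$. Parts (b) and (c), which are needed for Theorem \ref{thm rd}, go beyond what it predicts, since it allows arbitrarily deep wild ramification. On the other hand, our $S$ and $C$ are enormous, and we do not prove the conjecture for small sets such as $\{2,3,5\}$. Nor do we decide which of $A_m$ and $S_m$ occurs for a given $m$.
\end{rmk}

\begin{rmk}\label{rmk credit}
Several ideas in the proof are due to others. Specializing Hurwitz covers to obtain full fields is the proposal of \cite{RV}. Our monodromy computation adapts arguments of Livingston \cite{Livingston} and of Dunfield and Thurston \cite[\S\S6--7]{DT}. Proving that a fiber is connected by means of power series with integral coefficients is a method of Harbater \cite{Harbater88} and Ihara \cite{Ihara}. The tower in \S\ref{sec4.3} is a variant of the one constructed by Chenal \cite{Chenal}, who applies the Golod--Shafarevich inequality to Galois coinvariants of a geometric fundamental group and reports a similar construction by Keller and Pagano. Our version imposes conditions at three primes by patching in the manner of \cite{Harbater87}.

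What we add is a way to combine these tools over $\Q$ with bounds independent of the level in the tower. The Hurwitz covers descend from the curves of the tower to one fixed punctured line. There they have a common $p$-adic radius of splitting (Lemma \ref{lemma admissible}), and their fibers have a common splitting field at each wild prime (Proposition \ref{prop wild}).
\end{rmk}

\subsection{Outline of the paper}\label{sec1.2}

Section \ref{sec2} is topological. It shows that moving a single branch point on a surface of large genus permutes certain covers through at least the alternating group (Theorem \ref{thm top}). In \S\ref{sec3} we deduce Theorem \ref{thm rd} from Theorem \ref{thm main} and give an application to infinite Galois extensions. The proof of Theorem \ref{thm main} occupies \S\ref{sec4}.

\section{The monodromy of a moving branch point}\label{sec2}

We first fix a simple group and recall the point-pushing action. We then state Theorem \ref{thm top} and derive it from a transitivity lemma for mapping class groups.

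\subsection{Covers, mapping class groups, and point pushing}\label{sec2.1}

Throughout the paper, $T=\mathrm{PSL}_2(\F_8)$. This is a simple group of order $504=2^3\cdot3^2\cdot7$ and exponent $126$. It satisfies $H_1(T,\Z)=H_2(T,\Z)=0$, and all of its involutions are conjugate. We fix an involution $\iota\in T$.

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $x\in\Sigma$. A \emph{$T$-cover of $(\Sigma,x)$} is a connected Galois cover of $\Sigma$ with group isomorphic to $T$ which is unramified away from $x$ and has ramification index $2$ over $x$. The identification of the group with $T$ is not part of the data. Let $\cH(\Sigma,x)$ be the set of isomorphism classes of $T$-covers, and let $m(g)$ be its cardinality.

Let $\Sigma_g^1$ be the surface obtained by removing a small open disk around $x$, with a basepoint on its boundary loop $\partial$. Then $\cH(\Sigma,x)$ is the set of kernels of surjections $f:\pi_1(\Sigma_g^1)\to T$ with $f(\partial)=\iota$. Since $T$ is perfect, such a surjection exists in some genus $h$. On each further handle we may send the two standard generators to $u$ and $1$, for any $u\in T$. Hence $m(g)\ge 504^{g-h}/|\Aut(T)|$ for $g\ge h$, and $m(g)\to\infty$.

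The mapping class group of $(\Sigma,x)$ acts on $\cH(\Sigma,x)$. By the Birman exact sequence it contains $\pi_1(\Sigma,x)$ as the normal subgroup of point pushes, and so we obtain an action
$$\Push:\pi_1(\Sigma,x)\to\Sym(\cH(\Sigma,x)).$$
If $\gamma$ is a simple loop, and $\gamma_+$ and $\gamma_-$ are the suitably labeled boundary curves of an annular neighborhood of it, then $\Push(\gamma)$ is induced by the product of commuting Dehn twists $D_{\gamma_+}D_{\gamma_-}^{-1}$. See \cite[\S4.2]{FM} for these facts.

\subsection{Description of the point-pushing action}\label{sec2.2}

Part (b) of the next theorem will make our fields full, and part (a) will be used to tell them apart.

\begin{thm}\label{thm top}
The following hold for all sufficiently large $g$.

a) If $\gamma$ is a nonseparating simple loop based at $x$, then $\Push(\gamma)^{126}=1$ and $\Push(\gamma)^{63}\neq1$.

b) The image of $\Push$ contains the alternating group on $\cH(\Sigma,x)$.
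\end{thm}

\subsection{Proof of Theorem \ref{thm top}}\label{sec2.3}

For closed surfaces, the following lemma is contained in \cite{Livingston} and \cite[\S6]{DT}. We repeat the argument because we need a boundary component.

\begin{lemma}\label{lemma transitive}
Let $G$ be a finite group with $H_2(G,\Z)=0$, and let $c\in G$. For large $g$, any two surjections $\pi_1(\Sigma_g^1)\to G$ which send $\partial$ to $c$ differ by a homeomorphism of $\Sigma_g^1$ fixing the boundary pointwise.
\end{lemma}

\begin{proof}
Let $O_g$ be the finite set of such surjections up to such homeomorphisms. Suppose that $\Sigma_{g+1}^1$ is obtained from $\Sigma_g^1$ by adding a tube. Killing the meridian of the tube gives the quotient $\pi_1(\Sigma_g^1)*\langle\lambda\rangle$ of $\pi_1(\Sigma^1_{g+1})$, where $\lambda$ runs once along the tube. So a surjection $f$ on $\Sigma_g^1$ and a value for $\lambda$ determine a surjection on $\Sigma_{g+1}^1$. Dragging one foot of the tube around a loop $\alpha$ fixes the factor $\pi_1(\Sigma_g^1)$ and replaces $\lambda$ by $\alpha\lambda$. As $f$ is surjective, the resulting element of $O_{g+1}$ does not depend on the value of $\lambda$. This defines a map $s:O_g\to O_{g+1}$.

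We claim that $s:O_{g-1}\to O_g$ is surjective for $g\ge2|G|$. Given $f$, at most $|G|$ of the handles suffice to generate $G$. In the complement of a subsurface containing these handles and the basepoint, choose disjoint nonseparating curves in $|G|$ further handles. Together with one more curve they bound a disk with $|G|$ holes. Let $u_1,\dots,u_{|G|}$ be standard generators of its fundamental group, one around each hole. Every product $u_iu_{i+1}\cdots u_j$ is freely homotopic to a simple closed curve, and this curve is nonseparating because its homology class is nonzero. Two of the $|G|+1$ elements $f(u_1\cdots u_j)$, for $0\le j\le|G|$, coincide, so $f$ kills one of these curves. Surgery along it leaves a surjection on a surface of genus $g-1$, whose image under $s$ is the class of $f$. This proves the claim. The numbers $|O_g|$ are thus eventually nonincreasing, and $s$ is bijective in all large genera.

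Now let $f_0$ and $f_1$ represent two elements of $O_g$. Realize them by maps $\Sigma_g^1\to BG$ which agree on the boundary, and join the two surfaces by a cylinder. The resulting closed surface bounds over $BG$, because the oriented bordism group $\Omega_2(BG)=H_2(G,\Z)$ vanishes. We obtain a connected oriented cobordism between the two copies of $\Sigma_g^1$, which is a product along their boundaries and carries a map to $BG$. Choose a handle decomposition of it with only $1$-handles followed by $2$-handles. The middle surface, say of genus $g+h$, is obtained from either end by adding $h$ tubes whose meridians map trivially to $G$. Therefore $s^h(f_0)=s^h(f_1)$, and for large $g$ we conclude that $f_0=f_1$ in $O_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm top}]
The $126$th power of a Dehn twist changes a loop by inserting $126$th powers of loops, so it fixes every homomorphism to $T$. Hence $\Push(\gamma)^{126}=1$.

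The complement of an annular neighborhood of $\gamma$ is connected of genus $g-1$. For large $g$ its fundamental group has a surjection to $T$ sending $\gamma_+$ to $\iota$ and $\gamma_-$ to $1$. This extends to a surjection $f$ on $\pi_1(\Sigma\smallsetminus\{x\})$ which sends a loop around $x$ to an involution. Let $f'$ be the composite of $f$ with $D_{\gamma_+}^{63}D_{\gamma_-}^{-63}$. Then $f'$ agrees with $f$ on the complement of the annulus, while their values on a loop crossing the annulus once differ by an involution. If the kernels were equal, $f'$ would be the composite of $f$ with an automorphism of $T$. The first property forces this automorphism to be trivial, which contradicts the second. This proves (a).

Six distinct elements of $\cH(\Sigma,x)$ are the kernels of six surjections to $T$ sending $\partial$ to $\iota$. As $T$ is nonabelian and simple, their product is a surjection to $T^6$. We have $H_2(T^6,\Z)=0$ by the K\"unneth formula. By Lemma \ref{lemma transitive}, the mapping class group therefore acts $6$-transitively on $\cH(\Sigma,x)$ for large $g$. By the classification of finite simple groups, a finite $6$-transitive group contains the alternating group (see \cite{Cameron}). The image of $\Push$ is a normal subgroup of this group, and it is nontrivial by (a). This proves (b).
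\end{proof}

\section{Applications}\label{sec3}

In this section we assume Theorem \ref{thm main}. Nothing here is used in its proof.

\subsection{Root discriminants}\label{sec3.1}

For $p\in\{2,3,7\}$, let $d_p$ be the valuation of the different of $E_p/\Q_p$, normalized so that $p$ has valuation $1$. Put
$$C=2^{d_2}\,3^{d_3}\,7^{d_7}\prod_{p\in S\smallsetminus\{2,3,7\}}p.$$

\begin{proof}[Proof of Theorem \ref{thm rd}]
If $L/\Q$ is Galois, the exponent of $p$ in $\rd(L)$ is the valuation of the different of a completion of $L$ above $p$. This is $0$ in the unramified case, less than $1$ in the tame case, and at most $d_p$ if $L$ embeds in $E_p$. So conditions (a), (b) and (c) of Theorem \ref{thm main} imply $\rd(L)\le C$. For $m\ge7$, each of $A_m$ and $S_m$ has a single conjugacy class of subgroups of index $m$. Hence non-isomorphic full fields of degree $m$ have different Galois closures.
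\end{proof}

\subsection{Infinite extensions}\label{sec3.2}

An infinite extension of a number field which is solvable of finite derived length never has bounded root discriminant \cite{Leshin}. Products of nonabelian simple groups behave differently.

\begin{cor}\label{cor infinite}
There is a Galois extension $\mathcal L/\Q$, all of whose finite subextensions have root discriminant at most $C$, such that $\Gal(\mathcal L/\Q)$ has an open subgroup isomorphic to $\prod_{i\ge1}A_{m_i}$ for some sequence $m_1<m_2<\cdots$.
\end{cor}

\begin{proof}
Take fields $L_i$ as in Theorem \ref{thm main} with $5\le m_1<m_2<\cdots$, and let $\mathcal L$ be their compositum. Conditions (a), (b) and (c) pass to finite composita, which gives the bound. The quadratic subfields of the $L_i$ are unramified outside $S$, so they generate a number field $F$. The group $\Gal(\mathcal L/F)$ is a closed subgroup of $\prod A_{m_i}$ which surjects onto every factor. The factors are pairwise non-isomorphic simple groups, so it is the whole product.
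\end{proof}

\section{Proof of the main theorem}\label{sec4}

We first give a criterion for infinitely many covers of the line to have connected fibers over one and the same integer. We then construct covers which satisfy the criterion and study their fibers.

\subsection{Reduction to a problem about covers of the line}\label{sec4.1}

Let $B$ be a nonempty finite set of positive integers, and let $\mu$ be its largest element. Let $S_0$ be the set of primes $p\le\mu$. Put $U=\PP^1_\Q\smallsetminus B$, with coordinate $z$, and fix a real number $0<\delta\le1/\mu$. The $p$-adic disk $\{|z|<\delta\}$ does not meet $B$.

\begin{dfn}\label{dfn admissible}
A finite \'etale cover $Y\to U$ is \emph{$\delta$-admissible} if

a) for each prime $p\notin S_0$, it is unramified at the prime ideal $p\Z[z]$ of $\Z[z]$; and

b) for each $p\in S_0$, the cover $Y^{\an}_{\C_p}$ splits over $\{|z|<\delta\}$.
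\end{dfn}

Fiber products, connected components and intermediate covers of $\delta$-admissible covers are $\delta$-admissible. The same therefore holds for Galois closures.

\begin{prop}\label{prop specialization}
There is an integer $t>\mu$, with $|t|_p<\delta$ for all $p\in S_0$, such that the fiber $Y_t$ of every connected $\delta$-admissible cover $Y\to U$ is connected.
\end{prop}

\begin{proof}
Let $c$ be a positive integer whose prime factors lie in $S_0$, with $|c|_p<\delta$ for all $p\in S_0$. For each $\beta\in B$, the quotient $c/\beta$ is an integer. We look for an integer $j$ such that none of the numbers $(c/\beta)j-1$ is divisible by the square of a prime outside $S_0$. The number of $j\in[1,J]$ which fail is at most
$$|B|\sum_{\mu<p\le\sqrt{cJ}}\Big(\frac{J}{p^2}+1\Big).$$
Since $|B|\sum_{p>\mu}p^{-2}<|B|/\mu\le1$, infinitely many $j$ succeed. We may thus choose $t=cj$ so that
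\begin{equation}\label{eq t}
v_p(t-\beta)\le1\ \text{ for all }p\notin S_0\text{ and }\beta\in B,\qquad (t-\mu)\,\delta^{|S_0|}>1.
\end{equation}

It suffices to prove that a connected $\delta$-admissible cover with a rational point over $t$ has degree $1$. Indeed, let $\widetilde Y$ be the Galois closure of a connected $\delta$-admissible cover, and let $D$ be a decomposition group over $t$. Then $\widetilde Y/D$ has a rational point over $t$, so $D$ is the whole Galois group.

Let $Y$ therefore be connected and $\delta$-admissible, with a point $y\in Y(\Q)$ over $t$. Let $A$ be the integral closure of $\Z[z]$ in $\Q(Y)$. Take $\varphi\in A$, and write $\sum a_i(z-t)^i\in\Q[[z-t]]$ for its expansion at $y$. The complex radius of convergence is at least $t-\mu$. For $p\in S_0$ the $p$-adic radius is at least $\delta$, by condition (b) and the inequality $|t|_p<\delta$.

We claim that all $a_i$ are $p$-integral for $p\notin S_0$. Let $\breve\Z_p$ be the ring of Witt vectors of $\overline\F_p$, and put $O=\breve\Z_p[[z-t]]$. The ring $A\otimes_{\Z[z]}O$ is a product of normal local rings which are finite over $O$. The point $y$ determines one factor $A'$ and a homomorphism $A'\to\breve\Z_p$ sending $z$ to $t$. At most one $\beta\in B$ is congruent to $t$ modulo $p$. By condition (a), the extension $A'/O$ is unramified at every prime of height one, except possibly at $(z-\beta)$ for this $\beta$. If there is no such $\beta$, then $A'=O$ by purity of the branch locus. Otherwise, purity and Abhyankar's lemma \cite[XIII.5.2 and XIII.5.3]{SGA1} give
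$$A'\cong O[u]/(u^e-(z-\beta))$$
for some $e\ge1$; the ramification along $(z-\beta)$ is tame because its residue field has characteristic $0$. Then $t-\beta$ is an $e$th power in $\breve\Z_p$. It has valuation $1$ by \eqref{eq t}, so $e=1$. In both cases the expansion of $\varphi$ lies in $O$, which proves the claim.

If infinitely many $a_i$ were nonzero, the product formula would now give
$$1\le\limsup_{i\to\infty}\Big(|a_i|\prod_{p\in S_0}|a_i|_p\Big)^{1/i}\le\frac1{(t-\mu)\,\delta^{|S_0|}}<1.$$
Thus every $\varphi\in A$ is a polynomial in $z$, and $\Q(Y)=\Q(z)$.
\end{proof}

\subsection{Moving a branch point in a $p$-adic disk}\label{sec4.2}

Let $Z$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a field of characteristic $0$. For a geometric point $x$ of $Z$, define $T$-covers of $(Z,x)$ and the set $\cH(Z,x)$ as in \S\ref{sec2.1}. These sets are the geometric fibers of a finite \'etale cover
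$$H_Z\to Z$$
of degree $m(g)$. This follows from \cite[XIII.2.9]{SGA1}, applied to the complement of the diagonal in $Z\times Z$, fibered over the first factor. The formation of $H_Z$ commutes with extension of the base field and with automorphisms of $Z$. If $x$ is rational over a field $F$, then $G_F$ acts on the fiber over $x$ by conjugating covers. Over $\C$, the monodromy of $H_Z$ is the action $\Push$.

We will use the following theorem of L\"utkebohmert \cite[Theorem 2.2]{Lutkebohmert}; see also \cite[Theorem 2.4.3]{Ramero}. It is stated there for closed annuli and any fixed degree. The form below follows by exhausting an open annulus by closed ones.

\begin{thm}[L\"utkebohmert]\label{thm annulus}
For each prime $p$ there is a constant $b_p\in(0,1]$ with the following property. For $0\le s_1<s_2$, every finite \'etale cover of degree $504$ of the annulus $\{s_1<|u|<s_2\}$ over $\C_p$ restricts over $\{s_1/b_p<|u|<b_ps_2\}$ to a disjoint union of Kummer covers $v^e=u$.
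\end{thm}

We will also use two standard facts. Finite analytic covers of a projective curve, and morphisms between them, are algebraic (GAGA). The binomial series for $\sqrt{1+w}$ converges for $|w|<|4|_p$.

\begin{lemma}\label{lemma disk}
Let $Z$ be defined over $\C_p$, and suppose that a coordinate $u$ identifies an open subspace of $Z^{\an}$ with the disk $\{|u|<s\}$. Then $H_Z^{\an}$ splits over $\{|u|<|4|_p\,b_p\,s\}$.
\end{lemma}

\begin{proof}
Let $x_0$ be the point $u=0$. Let $\xi$ be any point of the smaller disk, with completed residue field $F$. Let $x\in Z(F)$ be the corresponding point, and put $a=u(x)$. We will construct $m(g)$ geometrically distinct $T$-covers of $(Z,x)$ defined over $F$. This shows that $\xi$ has $m(g)$ preimages. Then $H_Z^{\an}$ is a topological covering and a local isomorphism over the smaller disk, and it splits because a disk is simply connected.

We may assume that $a\ne0$. Cover $Z_F^{\an}$ by the open sets
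$$V_1=Z_F^{\an}\smallsetminus\{|u|\le|a/4|\},\qquad V_2=\{|u|<b_ps\}.$$
Their intersection is an annulus on which $(u-a)/u$ is a square.

Let $W$ be a $T$-cover of $(Z,x_0)$. Apply Theorem \ref{thm annulus} to the punctured disk $\{0<|u|<s\}$. The ramification index over $x_0$ is $2$, so over $V_2$ the cover $W$ is a disjoint union of copies of $v^2=u$. Replace each of these by a copy of $v^2=u-a$, which is isomorphic to it over $V_1\cap V_2$. By GAGA the result is a cover $W'\to Z_F$, branched only over $x$ and with index $2$ there.

An isomorphism over $V_1\cap V_2$ between disjoint unions of copies of $v^2=u$ permutes the copies and changes signs. It therefore extends uniquely over $V_2$. The same is true for $v^2=u-a$, and it remains true over any complete extension of $F$. Consequently the action of $T$ over $V_1$ extends to $W'$. For the same reason, a geometric isomorphism $W_1'\cong W_2'$ yields an isomorphism $W_1\cong W_2$. Finally, each copy over $V_2$ has geometrically connected restriction to $V_1\cap V_2$. So $W$, its restriction to $V_1$, and $W'$ have the same number of geometric components. Thus $W\mapsto W'$ produces the required covers.
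\end{proof}

\subsection{Construction of a tower of curves}\label{sec4.3}

Fix a power $M>1$ of $42$ such that $32|M|_p<b_p^2$ for $p\in\{2,3,7\}$. For an integer $k\ge2$, to be chosen below, put
$$B_r=\{r+Mj:0\le j<k\}\quad(1\le r\le8),\qquad B=B_1\cup\dots\cup B_8.$$
We use the notation $\mu$, $S_0$ and $U$ of \S\ref{sec4.1} for this set $B$. We have $|B|=8k$, and $|S_0|=O(k/\log k)$ by Chebyshev's bound.

Let $X_r\to\PP^1_\Q$ be the cover obtained by adjoining the square roots of $(z-\beta)/(z-r)$ for all $\beta\in B_r\smallsetminus\{r\}$. It has group $Q_r\cong(\Z/2)^{k-1}$ and is branched exactly over $B_r$, with index $2$. The fiber product $X$ of the $X_r$ is geometrically connected, with group $Q=Q_1\times\dots\times Q_8$.

For $p\in\{2,3,7\}$, consider the following open subspaces of the analytic projective line over $\Q_p$:
$$D_r=\{|z-r|<1/8\},\qquad V=\{|z-r|>4|M|_p\text{ for }1\le r\le8\}.$$
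They cover the line. The disks $D_r$ are pairwise disjoint and do not meet the disk $\{|z|<1/8\}$, which lies in $V$. The binomial series gives a splitting of $X_r$ over the disk $\{|z-r|>4|M|_p\}$ around $\infty$. This disk contains $V$ and every $D_{r'}$ with $r'\ne r$.

\begin{dfn}\label{dfn standard}
A cover $Z\to\PP^1_\Q$ is \emph{standard} if it is geometrically connected, Galois with a $2$-group $\Gamma$ as its group, and satisfies the following for each $p\in\{2,3,7\}$. The cover $Z^{\an}_{\Q_p}$ splits over $V$, and over each $D_r$ it is a disjoint union of copies of the restriction of $X_r^{\an}$.
\end{dfn}

A standard cover is branched exactly over $B$, with index $2$. Its genus is therefore given by $2g-2=|\Gamma|(4k-2)$, and any morphism between standard covers is \'etale.

\begin{prop}\label{prop tower}
If $k$ is large enough, then for every $n$ there are standard covers $Z_0,Z_1,\dots,Z_n$ such that $Z_0$ has genus at least $n$, and $Z_1,\dots,Z_n$ are \'etale double covers of $Z_0$ which are pairwise non-isomorphic over $Z_{0,\overline\Q}$.
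\end{prop}

The proof uses the Golod--Shafarevich inequality in Vinberg's form \cite{GS,Vinberg}. Let a nontrivial finite $2$-group have a pro-$2$ presentation with $d$ generators, in which the $i$th relation lies in the $w_i$th term of the Zassenhaus filtration of the free group, with $w_i\ge2$. Then
\begin{equation}\label{eq GS}
1-d\tau+\sum_i\tau^{w_i}>0\qquad\text{for }0<\tau<1.
\end{equation}
The terms of this filtration are open normal subgroups, and the second term is the Frattini subgroup.

\begin{proof}[Proof of Proposition \ref{prop tower}]
Let $\Delta$ be the maximal pro-$2$ quotient of $\pi_1(U_{\overline\Q},0)$. It is free of rank $8k-1$, and the rational basepoint gives an action of $G_\Q$ on it. Let $\Phi$ be the free pro-$2$ product of $Q_1,\dots,Q_8$. Its Frattini quotient is $Q$, and it has a presentation with $d=8k-8$ generators and $\rho=4k(k-1)$ relations, all of them squares or commutators.

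We first treat the local conditions. Fix $p\in\{2,3,7\}$ and an embedding $\overline\Q\subset\overline\Q_p$. For a finite quotient $\Gamma$ of $\Phi$, take the split $\Gamma$-cover of $V$, and over each $D_r$ take the $\Gamma$-cover induced from $X_r$ along $Q_r\to\Gamma$. Glue these by the splittings given above. By GAGA we obtain a $\Gamma$-torsor over $U_{\Q_p}$ with a distinguished rational point over $0$. These pointed torsors are compatible as $\Gamma$ varies, so they define a homomorphism $\theta_p:\Delta\to\Phi$.

For $\Gamma=Q$ the construction returns $X$. Hence the composite $\Delta\to\Phi\to Q$ is surjective and independent of $p$. It follows that $\theta_p$ is surjective. By the five-term exact sequence in cohomology with coefficients in $\F_2$, its kernel is generated as a closed normal subgroup by at most $\rho+(8k-1-d)=\rho+7$ elements.

Next we treat the Galois action, as in \cite{Chenal}. It is unramified outside $S_0$ by \cite[XIII.4.3 and XIII.4.4]{SGA1}, because the points of $B\cup\{0\}$ are distinct modulo each prime outside $S_0$. It is trivial on the Frattini quotient of $\Delta$, because every double cover of $U_{\overline\Q}$ is defined over $\Q$. The automorphisms of $\Delta$ which are trivial on the Frattini quotient form a pro-$2$ group. So the image of $G_\Q$ is a pro-$2$ group whose quadratic characters are unramified outside $S_0$. By the Burnside basis theorem it has at most $|S_0|+1$ topological generators $\sigma_i$.

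Let $\gamma_1,\dots,\gamma_{8k-1}$ generate $\Delta$. Define $\Lambda$ to be the quotient of $\Delta$ by the closed normal subgroup generated by
$$\ker\theta_2,\qquad\ker\theta_3,\qquad\ker\theta_7,\qquad\text{and all }\ \sigma_i(\gamma_j)\gamma_j^{-1}.$$
The map $\Delta\to\Lambda$ is invariant under each $\sigma_i$, and hence under $G_\Q$. It therefore extends to a homomorphism $\pi_1(U,0)\to\Lambda$ which kills the section $G_\Q$ given by $0$. Each open normal subgroup $N$ of $\Lambda$ thus defines a geometrically connected Galois cover $Z_N\to\PP^1_\Q$ with group $\Lambda/N$.

All of the elements which we have killed map trivially to $Q$, so $\Lambda$ surjects onto $Q$. Suppose that $N$ lies in the kernel of this surjection. For $p\in\{2,3,7\}$, the group $\Lambda/N$ is a quotient of $\Phi$ through $\theta_p$, and each $Q_r$ injects into it. The cover $Z_{N,\Q_p}$ and the glued cover define the same homomorphism on $\pi_1(U_{\Q_p},0)$, since they agree on the geometric part and both kill the section at $0$. Therefore $Z_N$ is standard.

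It remains to count relations. View $\Lambda$ as a quotient of $\Phi$ through $\theta_2$. It has a presentation with $d$ generators and at most
$$\rho'=\rho+2(\rho+7)+(8k-1)(|S_0|+1)=12k^2+o(k^2)$$
relations, all in the Frattini subgroup of the free group. Since $d^2/4=16(k-1)^2$, we can fix $k$ so that $\eta=1-4\rho'/d^2$ is positive.

For $j\ge2$, let $\Lambda_j$ be the image in $\Lambda$ of the $j$th Zassenhaus subgroup, and put
$$e_j=\dim_{\F_2}\Lambda_j/\Lambda_j^2[\Lambda_j,\Lambda].$$
Then $\Lambda_j$ is normally generated by $e_j$ elements. Applying \eqref{eq GS} to $\Lambda/\Lambda_j$ with $\tau=2/d$ gives $e_j>\eta(d/2)^j$. So $e_j\to\infty$, and hence also $[\Lambda:\Lambda_j]\to\infty$. The group $\Lambda_j$ maps trivially to $Q$, and it has $2^{e_j}-1$ open subgroups of index $2$ which are normal in $\Lambda$. For large $j$, the cover $Z_0=Z_{\Lambda_j}$ and the covers attached to $n$ of these subgroups are as required.
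\end{proof}

From now on we fix such a $k$.

\subsection{Descent of the Hurwitz covers to the line}\label{sec4.4}

Let $Z$ be a standard cover with group $\Gamma$ and genus $g$, and let $Z^\circ\subset Z$ be the preimage of $U$. The group $\Gamma$ acts on $H_Z$ compatibly with its free action on $Z^\circ$. So the restriction of $H_Z$ to $Z^\circ$ descends to a finite \'etale cover
$$Y_Z\to U\quad\text{of degree }m(g),\qquad Y_Z\times_UZ^\circ\cong H_Z|_{Z^\circ}.$$

Let $F$ be a field of characteristic $0$ and let $t\in U(F)$. A geometric point of $Y_Z$ over $t$ is a $\Gamma$-orbit of pairs $(x,W)$, where $x$ lies over $t$ and $W\in\cH(Z,x)$. Since $Z\to\PP^1$ is Galois, two pairs lie in the same orbit exactly when the composites $W\to Z\to\PP^1$ are isomorphic covers of $\PP^1_{\overline F}$. Thus the fiber over $t$ is a set of isomorphism classes of covers of $\PP^1_{\overline F}$ branched over $B\cup\{t\}$, on which $G_F$ acts by conjugation.

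\begin{lemma}\label{lemma tame}
Let $F$ be the fraction field of a strictly Henselian discrete valuation ring of characteristic $0$ and residue characteristic $p\notin\{0,2,3,7\}$, and let $t\in U(F)$. Then $G_F$ acts on the fiber of $Y_Z$ over $t$ through a group of order prime to $p$. The action is trivial if the points of $B\cup\{t\}$ have distinct reductions.
\end{lemma}

\begin{proof}
The monodromy group of a composite $W\to\PP^1$ is an extension of $\Gamma$ by a subgroup of a power of $T$, so its order is prime to $p$. The action on the fiber is therefore induced by the outer action of $G_F$ on the maximal prime-to-$p$ quotient of $\pi_1(\PP^1_{\overline F}\smallsetminus(B\cup\{t\}))$. Since the punctures are $F$-rational, this outer action factors through the maximal prime-to-$p$ quotient of $G_F$. A generator of that quotient acts as a product of Dehn twists determined by the intersection multiplicities of the punctures, and the product is empty if their reductions are distinct. See \cite[Corollary 1.16]{Kisin} and \cite[Theorems 1.2 and 2.4]{HY}; the case of distinct reductions is Grothendieck's specialization theorem.
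\end{proof}

\begin{lemma}\label{lemma admissible}
Put $\delta=\mu^{-1}\min_{p\in S_0}|4|_p\,b_p$. Then $Y_Z$ is $\delta$-admissible for every standard cover $Z$.
\end{lemma}

\begin{proof}
For $p\notin S_0$, apply Lemma \ref{lemma tame} to the strict Henselization of $\Z[z]$ at $p\Z[z]$, taking for $t$ the generic point of $U$. This gives condition (a).

Let $p\in S_0$. We claim that $Z^{\an}_{\C_p}$ splits over $\{|z|<1/\mu\}$. For $p=2$, this disk lies in $V$. For odd $p$, the cover is a tower of \'etale double covers over the disk. Every \'etale double cover of a disk splits, because on each closed subdisk all line bundles are trivial and all units are squares. This proves the claim. Over one component of the preimage of the disk, $H_Z$ is identified with $Y_Z$. Condition (b) now follows from Lemma \ref{lemma disk}.
\end{proof}

\begin{lemma}\label{lemma distinct}
Let $Z_0,\dots,Z_n$ be as in Proposition \ref{prop tower}, with $n$ large. Then $Y_{Z_1},\dots,Y_{Z_n}$ have a common degree $m$, their geometric monodromy groups contain $A_m$, and they are pairwise non-isomorphic as covers of $U$.
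\end{lemma}

\begin{proof}
The curves $Z_1,\dots,Z_n$ have the same genus. The map $\pi_1(Z_i^\circ(\C))\to\pi_1(Z_i(\C))$ is surjective, so the assertion about monodromy follows from Theorem \ref{thm top}(b).

Let $i$ and $j$ be distinct positive indices. The double covers $Z_i$ and $Z_j$ correspond to distinct nonzero characters of $H_1(Z_0(\C),\F_2)$. Choose a class killed by the first but not by the second. Represent it by a nonseparating simple loop $\gamma$ which lies in $Z_0^\circ(\C)$, and let $\bar\gamma$ be its image in $U(\C)$. Then $\gamma$ lifts to a simple loop on $Z_i(\C)$, and $\gamma^2$ lifts to a simple loop on $Z_j(\C)$. Both lifts are nonseparating, because their images in $H_1(Z_0(\C),\Z)$ are nonzero. By Theorem \ref{thm top}(a), the loop $\bar\gamma^{126}=(\bar\gamma^2)^{63}$ has trivial monodromy in $Y_{Z_i}$ and nontrivial monodromy in $Y_{Z_j}$.
\end{proof}

\subsection{The primes $2$, $3$ and $7$}\label{sec4.5}

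At these primes Lemma \ref{lemma tame} does not apply. We use instead the fact that all standard covers are assembled from the same nine pieces.

\begin{prop}\label{prop wild}
Let $p\in\{2,3,7\}$, and let $t\in\Q_p$ satisfy $|t|_p<1/8$. There is a finite Galois extension $E_p/\Q_p$ such that, for every standard cover $Z$, the group $G_{E_p}$ acts trivially on the fiber of $Y_Z$ over $t$.
\end{prop}

\begin{proof}
Put $s_1=4|M|_p/b_p$ and $s_2=b_p/8$. We have $s_1<s_2$ by the choice of $M$. Shrink $V$ and $D_r$ to
$$V'=\{|z-r|>s_1\text{ for }1\le r\le8\},\qquad D'_r=\{|z-r|<s_2\}.$$
These sets still cover the line, and they meet in the annuli $A'_r=\{s_1<|z-r|<s_2\}$. Let $X'_r$ be the preimage of $D'_r$ in $X_r^{\an}$. Choose points $a_r\in A'_r(\overline\Q_p)$.

Consider all covers of degree $504$, possibly disconnected, of the following two kinds:
\begin{itemize}
\item covers of $\PP^1_{\C_p}$ unramified outside $\{1,\dots,8,t\}$;
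\item covers of some $X_{r,\C_p}$ unramified outside the points over $\infty$.
\end{itemize}
There are finitely many up to isomorphism, and each is defined over $\overline\Q_p$. Choose a finite Galois extension $E=E_p$ of $\Q_p$, containing the $a_r$, over which each of them has a model in which all points over $a_1,\dots,a_8$ are rational. The field $E$ does not depend on $Z$.

Now let $Z$ be standard. Then $Z^{\an}_{\Q_p}$ is a union of open pieces which are copies of $V'$ and of the $X'_r$. The overlaps are disjoint unions of copies of the $A'_r$, and there are no triple overlaps. Since $t\in V$, there is a point $x\in Z(\Q_p)$ over $t$. The fiber of $Y_Z$ over $t$ is isomorphic to $\cH(Z,x)$ as a $G_{\Q_p}$-set.

Let $W$ be a $T$-cover of $(Z,x)$ over $\C_p$. Each copy of $A'_r$ lies in a copy of the annulus $V\cap D_r$, which does not contain $x$. By Theorem \ref{thm annulus}, the restriction of $W$ to each copy of $A'_r$ is a disjoint union of Kummer covers $v^e=z-r$.

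The line is obtained from $V'$ by attaching the disks $D'_r$ along the annuli $A'_r$. Likewise $X_r^{\an}$ is obtained from $X'_r$ by attaching copies of the disk $\{|z-r|>s_1\}$ along copies of $A'_r$. A Kummer cover extends over these disks, with branching only at $z=r$ in the first case and at $z=\infty$ in the second. By GAGA, the restriction of $W$ to each piece is therefore the restriction of a cover in our finite list. So it is the base change of a cover of that piece defined over $E$, in which the points over the $a_r$ are rational.

The cover $W$ is obtained by gluing these base changes along isomorphisms over the copies of the $A'_r$. Let $\psi$ be one of these isomorphisms, and let $\sigma\in G_E$. Then $\sigma(\psi)$ and $\psi$ agree on the fiber over $a_r$, because the source and target fibers consist of $E$-rational points. Two morphisms of finite \'etale covers of a connected space which agree on a fiber are equal, so $\sigma(\psi)=\psi$. Hence the conjugate $\sigma(W)$ is glued from the same data as $W$, and $\sigma(W)\cong W$ by GAGA.
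\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{sec4.6}

Take $B$ as in \S\ref{sec4.3} and $\delta$ as in Lemma \ref{lemma admissible}. Let $t$ be the integer given by Proposition \ref{prop specialization}. Let $S$ consist of $S_0$ and the prime divisors of $\prod_{\beta\in B}(t-\beta)$. For $p\in\{2,3,7\}$ we have $|t|_p<\delta\le1/8$, and we take $E_p$ from Proposition \ref{prop wild}. None of these choices depends on $n$.

Given $n$, apply Proposition \ref{prop tower} with a sufficiently large integer in place of $n$, and keep $n$ of the double covers. By Lemmas \ref{lemma admissible} and \ref{lemma distinct}, we obtain pairwise non-isomorphic connected $\delta$-admissible covers $Y_1,\dots,Y_n$ of $U$, of a common degree $m\ge n$, whose Galois closures have group $A_m$ or $S_m$. By Proposition \ref{prop specialization}, these covers and their Galois closures have connected fibers over $t$. The fiber of $Y_i$ is thus the spectrum of a full field $K_i$ of degree $m$.

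Suppose that $K_i\cong K_j$. Then the fiber of $Y_i\times_UY_j$ over $t$ has a closed point of degree $m$. The component containing this point is $\delta$-admissible, so its fiber is connected, and it has degree $m$ over $U$. It therefore maps isomorphically to both $Y_i$ and $Y_j$, and $i=j$.

Finally, apply Lemma \ref{lemma tame} to the maximal unramified extension of $\Q_p$ for $p\notin\{2,3,7\}$. It shows that the Galois closure of $K_i$ is tamely ramified at $p$. It also shows that it is unramified if $p\notin S$, since the points of $B\cup\{t\}$ are then distinct modulo $p$. This proves (a) and (b), and (c) follows from Proposition \ref{prop wild}. \qed

\end{document}
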